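\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\p}{\partial}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Generic scattering for critical NLS]{Generic scattering above the ground state mass for the critical NLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the focusing mass critical nonlinear Schr\"odinger equation in dimensions one and two. We prove that the initial data whose solution is global and scatters form an open and dense subset of an $L^2$ ball of radius strictly larger than the norm of the ground state. In this ball, blow up of any kind is therefore exceptional for the critical topology, and no threshold manifold separates it from scattering. The main step holds at arbitrary mass: a singularity made of one ground state bubble is removed by an arbitrarily small $L^2$ change of the initial data.
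\end{abstract}

\maketitle

\section{Introduction}

\subsection{General setting}
This paper concerns the equation
\begin{equation}\label{nls}
iu_t+\Delta u+|u|^{\frac4d}u=0,\qquad u(0)=u_0,\qquad x\in\RR^d,\quad d\in\{1,2\}.
\end{equation}
Put $p=1+\frac4d$ and $q=p+1$. Each $u_0\in L^2$ generates a maximal solution $u\in C([0,T),L^2)$, and $H^1$ regularity persists on $[0,T)$; see \cite{Caz}. If $u\in L^q([0,T)\times\RR^d)$, then $T=\infty$ and $u$ \emph{scatters}: $e^{-it\Delta}u(t)$ converges in $L^2$. We call $\cS_+$ the set of such data, and $\cS_-$ the corresponding set for negative times. Both are open in $L^2$. The flow preserves the mass $\|u\|_2^2$ and, in $H^1$, the momentum $\im\int\bar u\nabla u$ and the energy $E(u)=\frac12\|\nabla u\|_2^2-\frac1q\|u\|_q^q$.

Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^p=0$. Weinstein's inequality \cite{W1} reads
\begin{equation}\label{gn}
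E(f)\ge\tfrac12\Big(1-\big(\|f\|_2/\|Q\|_2\big)^{\frac4d}\Big)\|\nabla f\|_2^2 .
\end{equation}
Dodson \cite{Do} proved that all data with $\|u_0\|_2<\|Q\|_2$ scatter. At every larger mass there are Schwartz data of negative energy, and these blow up in finite time by the virial identity.

Slightly above the mass of $Q$, blow up in $H^1$ was described by Perelman \cite{Pe}, Merle and Rapha\"el \cite{MR1,MR2,MR3,MR4} and Rapha\"el \cite{Ra}. There is an $H^1$ open set of solutions obeying the log-log law $\|\nabla u(t)\|_2^2\sim\log|\log(T-t)|/(T-t)$. All other blow up solutions in this range satisfy $\|\nabla u(t)\|_2\gtrsim(T-t)^{-1}$. We use two results of this theory. Let $\La=\frac d2+y\cdot\nabla$, let $(\cdot,\cdot)$ be the real $L^2$ scalar product, and for $\e=\e_1+i\e_2$ set
\begin{gather*}
\cL_1=-\Delta+\tfrac{2p}dQ^{p-2}y\cdot\nabla Q,\qquad \cL_2=-\Delta+\tfrac2dQ^{p-2}y\cdot\nabla Q,\\
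H(\e)=(\cL_1\e_1,\e_1)+(\cL_2\e_2,\e_2),\qquad \cE(\e)=\int|\nabla\e|^2+|\e|^2e^{-|y|}.
\end{gather*}

\begin{proposition}[Spectral property \cite{MR1,FMR}]\label{pr:spec}
There is $c>0$ such that $H(\e)\ge c\,\cE(\e)$ for all $\e\in H^1$ with $\e_1\perp Q,\La Q,yQ$ and $\e_2\perp\La Q,\La^2Q,\nabla Q$.
\end{proposition}

For $d=1$ this is proved in \cite{MR1}. For $d=2$ the published proof \cite{FMR} is numerically assisted. Our two dimensional results rest on it, as does the log-log theory.

Write $f_{(\la,x_0,\gamma)}(x)=e^{i\gamma}\la^{-d/2}f((x-x_0)/\la)$. A solution $u\in C([0,T),H^1)$ with $T<\infty$ will be called a \emph{one bubble solution} if, for some parameters and some $u^*\in L^2$,
\begin{equation}\label{bubble}
\la(t)\to0\quad\text{and}\quad u(t)-Q_{(\la(t),x(t),\gamma(t))}\to u^*\ \text{ in }L^2\qquad\text{as }t\to T.
\end{equation}

\begin{theorem}[Quantization of the blow up mass \cite{MR3}]\label{th:MR}
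There is $\alpha^*>0$ such that every $H^1$ solution with $\|u_0\|_2^2<\|Q\|_2^2+\alpha^*$ which blows up in finite time is a one bubble solution.
\end{theorem}

For the mass critical gKdV equation, Martel, Merle, Nakanishi and Rapha\"el \cite{MMNR} determined how the different regimes fit together. In a weighted neighborhood of the soliton, blow up and exit from that neighborhood occur on two open sets, with a $C^1$ hypersurface between them. They point out that no such threshold had been constructed for \eqref{nls}. We study this question in $L^2$, the space left invariant by the symmetries of \eqref{nls}.

\subsection{Main result}
In $L^2$, it turns out that the blow up side has no interior.

\begin{theorem}[Generic scattering]\label{th:main}
Let $d\in\{1,2\}$. There is $\alpha^*>0$ such that $\cS_+\cap\cS_-\cap\mathcal B$ is open and dense, for the $L^2$ norm, in the ball
\[
\mathcal B=\{u_0\in L^2(\RR^d):\ \|u_0\|_2^2<\|Q\|_2^2+\alpha^*\}.
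\]
\end{theorem}

Theorem \ref{th:main} follows from Theorem \ref{th:MR} and the next statement, which involves no condition on the mass or on the blow up rate.

\begin{theorem}[Removal of a bubble]\label{th:remove}
Let $u$ be a one bubble solution on $[0,T)$. Let $w$ be the solution with $w(0)=u^*$, and let $T^*\in(0,\infty]$ be such that $w\in L^q([0,T^*)\times\RR^d)$. For every $\eta>0$, there exist times $t_n\uparrow T$ and solutions $v_n$ of \eqref{nls} such that
\[
\|v_n(0)-u(0)\|_2\le\eta,\qquad v_n\in L^q([0,t_n+T^*)\times\RR^d),
\]
and $v_n(T+t)\rightharpoonup w(t)$ in $L^2$ for $0<t<T^*$. In particular, if $u^*\in\cS_+$, then $u(0)$ lies in the closure of $\cS_+$.
\end{theorem}

\noindent{\bf Comments on the result}
\smallskip

\noindent\emph{1. Absence of a threshold manifold.} Every non scattering datum in $\mathcal B$ belongs to the boundary of $\cS_+$. Thus no $L^2$ hypersurface in $\mathcal B$ has scattering on one side and blow up on the other, even locally. An analogue of \cite{MMNR} for \eqref{nls} can only hold in a stronger topology. This contrasts with the cubic equation in $\RR^3$. There, a center-stable manifold exists in the critical space (Beceanu \cite{Be}), and it separates scattering from blow up in the radial energy space (Nakanishi and Schlag \cite{NS}).

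\smallskip
\noindent\emph{2. On the topology.} Theorem \ref{th:main} is false in $H^1$ by \cite{MR1}. For $d=2$, it is false in every $H^s$, $s>0$, by the stability theorem of Colliander and Rapha\"el \cite{CR}; see \cite{MMSZ} for higher dimensions. Fan and Mendelson \cite{FM} showed that log-log blow up also survives certain random $L^2$ perturbations with high probability. They record the question of its stability in $L^2$, and suggest a negative answer. A negative answer alone would allow nearby solutions to blow up at another rate, or at a later time. Theorem \ref{th:main} excludes every open set of non scattering solutions in $\mathcal B$. For instance, each Schwartz datum of negative energy in $\mathcal B$ is an $L^2$ limit of scattering Schwartz data.

\smallskip
\noindent\emph{3. Previous instability results.} Blow up solutions were approximated by global ones by Merle \cite{Me} at the minimal mass. Merle, Rapha\"el and Szeftel \cite{MRS} did so for radial Bourgain--Wang solutions \cite{BW}, whose profile $u^*$ is smooth and vanishes to high order at the singular point. See also Krieger and Schlag \cite{KS}. These works treat specially constructed solutions with the rate $(T-t)^{-1}$, whereas a density statement has to cover all blow up solutions.

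\smallskip
\noindent\emph{4. Origin of the tools.} Lemma \ref{le:disp} adapts the local virial estimate of \cite{MR1} and the sign argument of \cite{Ra}. Section \ref{s:shield} starts from the idea behind Carleman estimates with linear weights \cite{KSo,KPV}: some frequencies are solved forward in time and the others backward. The iteration there is in the spirit of Lebeau and Robbiano \cite{LR}. In Section \ref{s:destroy}, the solution is built at $t=-\infty$ as in \cite{BW}. The resonant frequencies are those of \cite{CKSTT} for $d=2$ and of \cite{GT} for $d=1$; see also \cite{CDS}. The last step uses inequalities of Ogawa and Tsutsumi \cite{OT} and Banica \cite{Ba}. The main new ingredients are Propositions \ref{pr:shield} and \ref{pr:destroy}.

\smallskip
\noindent\emph{5. Open questions.} We do not prove that scattering is dense at arbitrary mass, where Theorem \ref{th:MR} is not available. We also do not treat $d\ge3$ or the gKdV equation.

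\subsection{Notation}
We set $q'=q/p$, $N(z)=|z|^{p-1}z$, and
\[
P=i\p_t+\Delta,\qquad R(t,x)=e^{it}Q(x),\qquad\theta=0.995 .
\]
The function $N$ is a polynomial in $(z,\bar z)$, and $N'$ is its real differential. For a time interval $I$, we write $L^r(I)=L^r(I\times\RR^d)$ and $\|f\|_{S(I)}=\|f\|_{L^\infty(I,L^2)}+\|f\|_{L^q(I)}$.

The pseudo-conformal transform
\[
\cC f(t,x)=|t|^{-\frac d2}e^{i\frac{|x|^2}{4t}}f\Big(-\frac1t,\frac x{|t|}\Big)
\]
is an involution which preserves the $L^\infty_tL^2_x$ and $L^q_{t,x}$ norms. It satisfies $P\cC f=t^{-2}\cC Pf$ and $N(\cC f)=t^{-2}\cC N(f)$.

The following standard fact (see \cite{TVZ}) is called the \emph{perturbation lemma}. Suppose that $\|z\|_{S(I)}\le A$, that $Pz+N(z)=G$, and that $\|v_0-z(t_0)\|_2+\|G\|_{L^{q'}(I)+L^1(I,L^2)}\le\delta$, with $t_0\in I$ and $\delta$ small in terms of $A$. Then the solution with $v(t_0)=v_0$ exists on $I$, and $\|v-z\|_{S(I)}\le C(A)\delta$.

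The operators $L_+=-\Delta+1-pQ^{p-1}$ and $L_-=-\Delta+1-Q^{p-1}$ satisfy
\[
L_-Q=0,\quad L_-(yQ)=-2\nabla Q,\quad L_-(|y|^2Q)=-4\La Q,\quad L_+\La Q=-2Q,\quad[L_-,\La]=2\cL_2 .
\]
Finally, the propagator $\mathcal U$ of the linearized equation $Pf+N'(R)f=0$ satisfies
\begin{equation}\label{lin}
\|\mathcal U(t,t')\|_{H^m\to H^m}\lesssim\langle t-t'\rangle^3,\qquad m=0,1,2.
\end{equation}
For $m=1$ this is due to Weinstein \cite{W2}, together with \cite{Kw} when $d=2$. Since $\mathcal U$ preserves $\im\int f\bar g$, the bound holds in $H^{-1}$, and then in $L^2$ by interpolation. It holds in $H^2$ because the equation of $e^{-it}f$ is autonomous and $H^2$ is the domain of its generator.

\subsection{Sketch of the proof of Theorem \ref{th:remove}}
We rescale $u$ at a time $t_n$ close to $T$. The result $u_n$ is defined on a long interval $[-T_n,-1]$, and is close to $R$ near $t=-1$. At time $-T_n$ we add a small wave, located far away, which reaches the bubble at $t=0$ and destroys it.

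\smallskip
{\it -- Growth of perturbations.} Along $u_n$, an error made at time $t$ is amplified at most by $\exp(C|t|^{0.99})$ (Section \ref{s:dec}). The reason is that $u_n$ is very close to a soliton most of the time, and the flow linearized at a soliton grows polynomially.

\smallskip
{\it -- Protection of the bubble.} On its way, the wave interacts with the radiation of $u_n$, which is rough. This creates faster waves, which could reach the bubble too early. In Section \ref{s:shield} we cancel them by a negligible correction of the data. The perturbation near the bubble is then $O(\exp(-c|t|^{\theta}))$, and $\theta>0.99$.

\smallskip
{\it -- Destruction of the soliton.} The wave consists of three packets of large frequency $k$, in resonance with the frequency zero. For a suitable phase, their collision takes a mass of order $1/k$ away from the soliton. The later exchanges of mass are $O(1/k^2)$, so the core remains subcritical and the solution scatters (Section \ref{s:destroy}).

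\smallskip
These three facts are combined in Section \ref{s:end}.

\section{Decomposition and estimates for one bubble solutions}\label{s:dec}
In this section $u$ is a one bubble solution, and constants may depend on $u$.

\subsection{A dispersive estimate}
\begin{lemma}\label{le:disp}
For $t$ close to $T$, the parameters in \eqref{bubble} can be chosen of class $C^1$ so that, with $u=(Q+\e)_{(\la,x,\gamma)}$, $ds=\la^{-2}dt$ and $\cE=\cE(\e)$,
\begin{equation}\label{mod}
\Big|\frac{\la_s}\la\Big|+\Big|\frac{x_s}\la\Big|+|\gamma_s-1|\lesssim\cE^{\frac12},\qquad\|\e\|_q^q\lesssim\cE,
\end{equation}
\begin{equation}\label{disp}
\cE(t)\to0\quad\text{and}\quad\int_t^{\frac{t+T}2}\frac{\cE}{\la^2}\,dt'\to0\qquad\text{as }t\to T.
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1.} Modulation. By \eqref{bubble}, $\e$ is bounded in $L^2$ and tends to $0$ in $L^2_{loc}$. By the implicit function theorem, a change of the parameters which is $o(1)$ in the frame of the bubble gives
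\begin{equation}\label{orth}
(\e_1,\La Q)=(\e_1,yQ)=(\e_2,\La^2Q)=0.
\end{equation}
The new parameters are locally unique, hence $C^1$, and \eqref{bubble} still holds. The Gagliardo--Nirenberg inequality gives $\|\e\|_q^q\lesssim\cE$. We also use the standard bound $\int|\e|^2e^{-|y|/2}\lesssim\cE$.

We write $\cR$ for any quantity with the following property: for each $\delta>0$, there is $K$ such that $|\cR|\le\delta\cE+K\la^2$ near $T$. Let $\tilde u=\e_{(\la,x,\gamma)}$, so that $\tilde u\to u^*$. Given $\delta$, there is a Schwartz function $f$ with $\|\tilde u-f\|_2\le\delta$ near $T$. Hence
\[
\|\tilde u\|_q^q\le C\delta^{\frac4d}\|\nabla\tilde u\|_2^2+K,\qquad\Big|\int\bar{\tilde u}\nabla\tilde u\Big|\le\delta\|\nabla\tilde u\|_2+K .
\]
After rescaling, $\|\e\|_q^q=\cR$ and $|\int\bar\e\nabla\e|^2=\cR$. By Young's inequality, $\int|\e|^je^{-|y|/2}=\cR$ for $3\le j\le q$. The conservation of energy and momentum now gives
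\begin{equation}\label{cons}
2(\e_1,Q)=\int|\nabla\e|^2-\int Q^{p-1}(p\e_1^2+\e_2^2)+\cR,\qquad|(\e_2,\nabla Q)|^2=\cR.
\end{equation}
The localized terms in the first identity tend to $0$. Thus $\cE\to0$, and $(\e_1,Q)^2=\cR$.

Let $\mathcal N=N(Q+\e)-N(Q)-N'(Q)\e$ and $\mathcal D=\frac{\la_s}\la\La+\frac{x_s}\la\cdot\nabla$. The equation of $\e$ is
\begin{equation}\label{eqe}
\begin{aligned}
\p_s\e_1&=L_-\e_2+\mathcal D(Q+\e_1)+(\gamma_s-1)\e_2-\im\mathcal N,\\
\p_s\e_2&=-L_+\e_1+\mathcal D\e_2-(\gamma_s-1)(Q+\e_1)+\re\mathcal N.
\end{aligned}
\end{equation}
Differentiating \eqref{orth}, we obtain \eqref{mod}, and more precisely $|x_s/\la|\lesssim|(\e_2,\nabla Q)|+\cE$. In particular, $|x_s/\la|\cE^{1/2}=\cR$.

\smallskip
{\bf Step 2.} Local virial estimate. Let $b_0=(\e_2,\La Q)$. The quadratic part of $\re\mathcal N$ is $\frac2dQ^{p-2}(p\e_1^2+\e_2^2)$. By \eqref{orth}--\eqref{eqe},
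\[
\p_sb_0=2(\e_1,Q)+\frac2d\int Q^{p-2}\La Q\,(p\e_1^2+\e_2^2)+\cR=H(\e)+\cR .
\]
Let $\zeta$ be the linear combination of $|y|^2Q$ and $Q$ such that $(\zeta,\La Q)=1$ and $(\zeta,\La^2Q)=0$. Then $L_-\zeta=c_1\La Q$ with $c_1=4\|yQ\|_2^{-2}$. As $\La$ is skew-adjoint,
\[
(\La\zeta,\La Q)=0,\qquad2\cL_2\zeta=L_-\La\zeta-c_1\La^2Q,\qquad(\cL_2\zeta,\zeta)=0 .
\]
The first line of \eqref{eqe} therefore gives
\[
\p_s(\e_1,\zeta)=c_1b_0+\frac{\la_s}\la+O(\cE),\qquad\p_s(\e_1,\La\zeta)=2(\e_2,\cL_2\zeta)+O(\cE).
\]
Set $\ell=\la e^{-(\e_1,\zeta)}$ and $b=c_1b_0\big(1-(\e_1,\La\zeta)\big)$. Then $\ell/\la\to1$, $b\to0$, and
\[
b_s/c_1=H(\e)-2b_0(\e_2,\cL_2\zeta)+\cR=H(\e-ib_0\zeta)+\cR .
\]
The function $\e-ib_0\zeta$ satisfies the conditions of Proposition \ref{pr:spec}, except for the scalar products with $Q$ and $\nabla Q$, whose squares are $\cR$. Thus $b_s\ge c\,\cE(\e-ib_0\zeta)+\cR$. Since $\cE\lesssim\cE(\e-ib_0\zeta)+b^2$, there are $c_0,K>0$ such that, near $T$,
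\begin{equation}\label{vir}
b_s+\tfrac14b^2\ge c_0\cE-K\la^2,\qquad|\ell_s/\ell+b|\le K\cE .
\end{equation}

\smallskip
{\bf Step 3.} Integration. Let $\beta=b/\ell$. We claim that $(T-t)\beta^2\to0$. By \eqref{vir}, near $T$,
\[
\ell\beta_s\ge b_s+b^2-K|b|\cE\ge\tfrac34b^2-K\la^2 .
\]
So $\beta$ increases whenever $|\beta|$ exceeds a fixed constant. Either $\beta$ is bounded, and the claim holds, or $\beta\ge1$ is increasing near $T$. In the second case $\la\lesssim b$, and $\hat\ell=\ell e^{-Kb/c_0}$ satisfies $(\log\hat\ell)_s\le-b+O(b^2)\le-b/2$ by \eqref{vir}. Hence $\hat\ell_t\le-\beta/4$. It follows that $(T-t)\beta(t)\le4\hat\ell(t)$, so $(T-t)\beta^2\le8b\to0$.

We now integrate the first inequality in \eqref{vir} between the times $t$ and $(t+T)/2$. Since $b^2ds\le2\beta^2dt$, this gives \eqref{disp}.
\end{proof}

\subsection{Subexponential growth of perturbations}\label{ss:ren}
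Let $\delta_0>0$ be the absolute constant of Proposition \ref{pr:shield} below. By Lemma \ref{le:disp}, we can fix $t_0<T$ such that, for $t_0\le t<T$,
\begin{equation}\label{t0}
|\la\la_t|+|\la x_t|\le\tfrac12,\qquad\int_t^{\frac{t+T}2}\frac\cE{\la^2}\,dt'\le1,\qquad\|\tilde u\|_{L^q([t,\frac{t+T}2])}\le\frac{\delta_0}2 .
\end{equation}
Choose $t_n\uparrow T$ such that $\la_n:=\la(t_n)=\min_{[t_0,t_n]}\la$, and set
\begin{equation}\label{un}
u_n(t,x)=e^{-i(\gamma(t_n)+1)}\la_n^{\frac d2}\,u\big(t_n+\la_n^2(t+1),\,x(t_n)+\la_nx\big).
\end{equation}
The time $t_0$ becomes $-T_n$, where $T_n\to\infty$. For $j\ge0$, let $I_j=[-2^{j+1},-2^j]\cap[-T_n,-1]$.

Until the end of the section, $(\la,x,\gamma)$ are the parameters of $u_n$. They equal $(1,0,-1)$ at $t=-1$. On $[-T_n,-1]$ we have $\la\ge1$, and so $|x(t)|\le|t|$. Since $|(\la^2)_t|\le1$, the blow up time of $u_n$ is nonnegative. Each $I_j$ is therefore contained in one of the intervals in \eqref{t0}, and $\int_{I_j}\cE\,ds\le1$.

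For $k\ge2$, the integrals of $|Q_{(\la,x,\gamma)}|^q$ and $|R|^q$ over $\{x_1<-k|t|\}$ are $O((kt)^{-2})$. So there is an absolute constant $k_0$ such that
\begin{equation}\label{Wsmall}
\|(u_n-R)\one_{x_1<-k|t|}\|_{L^q(I_j)}\le\delta_0\qquad\text{for all }n,\ j\text{ and }k\ge k_0 .
\end{equation}
Moreover, \eqref{mod} and $\cE\to0$ give
\begin{equation}\label{conv}
\|u_n\|_{L^q(I_j)}^q\lesssim2^j,\qquad\lim_{n\to\infty}\|u_n-R\|_{L^q(I_j)}=0\quad\text{for each }j.
\end{equation}

\begin{proposition}[Stability of $u_n$]\label{pr:stab}
Let $A>0$ and $I=[t_1,t_2]\subset I_j$. Let $v$ solve \eqref{nls} on $I$, let $z\in C(I,L^2)$ satisfy $Pz+N(z)=G$, and assume that $\|v-u_n\|_{L^q(I)}+\|z-u_n\|_{L^q(I)}\le A$. Then
\[
\|v-z\|_{S(I)}\le C(A)\exp(2^{0.99j})\big(\|v(t_1)-z(t_1)\|_2+\|G\|_{L^{q'}(I)}\big),
\]
where $C(A)$ does not depend on $n$ or $j$.
\end{proposition}

\begin{proof}
Let $f=v-z$ and $L=L_0+2^{j/52}$, where $L_0$ is a large constant. As $\la\ge1$, the length of $I$ in the variable $s$ is at most $2^j$. We cut $I$ into at most $1+2^j/L$ blocks of $s$-length at most $L$. On a block $B$ with initial time $t_B$, we look for $a_B\ge1$ such that
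\[
\|f\|_{S(B)}\le a_B\big(\|f(t_B)\|_2+\|G\|_{L^{q'}(B)}\big).
\]
We always have $\|v\|_{L^q(B)}^q+\|z\|_{L^q(B)}^q\lesssim L$. Subdividing $B$ into $O(L)$ pieces and using the Strichartz estimates, we may take $a_B=e^{CL}$.

Call $B$ good if
\[
\int_B\cE\,ds+\|v-u_n\|_{L^q(B)}^q+\|z-u_n\|_{L^q(B)}^q\le L^{-50}.
\]
All blocks but $O(L^{50})$ are good. On a good block, we use the symmetries to assume that $t_B=0$, and that the parameters at this time are $(1,0,0)$. Since $\int_B\cE^{1/2}ds\le L^{-24}$, \eqref{mod} gives $B\subset[0,2L]$ and $|\la-1|+|x|+|\gamma-t|\lesssim L^{-23}$. As $q\le6$, we deduce that $\|v-R\|_{L^q(B)}+\|z-R\|_{L^q(B)}\lesssim L^{-8}$. By H\"older's inequality, $F=Pf+N'(R)f$ satisfies
\[
\|F\|_{L^{q'}(B)}\le\|G\|_{L^{q'}(B)}+CL^{-7}\|f\|_{L^q(B)} .
\]
On the other hand, \eqref{lin} and the Strichartz estimates on unit intervals give
\[
\|f\|_{S(B)}\lesssim L^{3+\frac2q}\big(\|f(0)\|_2+\|F\|_{L^{q'}(B)}\big).
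\]
For $L_0$ large, we may thus take $a_B=CL^4$ on good blocks. It remains to multiply the estimates over all blocks, and to note that
\[
\sum_B\log(2a_B)\lesssim(1+2^j/L)\log L+L^{51}\lesssim(1+j)2^{\frac{51}{52}j},\qquad\tfrac{51}{52}<0.99.\qedhere
\]
\end{proof}

\section{Construction of waves avoiding a half-space}\label{s:shield}
In this section $t\in[0,1]$, and all constants are absolute. Let $J_j=[2^{-j-1},2^{-j}]$ and
\[
\|f\|_X^2=\sum_{j\ge0}\|f\|_{L^q(J_j)}^2,\qquad\|F\|_Y^2=\sum_{j\ge0}\|F\|_{L^{q'}(J_j)}^2,\qquad\|f\|_Z=\|f\|_X+\|f\|_{L^\infty L^2}.
\]
We write $\|f\|_{Z[0,\sigma]}$ for the norm of $\one_{t\le\sigma}f$.

Suppose that $\|A(t,t')\|_{L^{q'}\to L^q}\lesssim|t-t'|^{-2/q}$. Then $F\mapsto\int A(t,t')F(t')dt'$ maps $L^{q'}(J_j)$ to $L^q(J_l)$ with norm $O(2^{-|j-l|/q})$. This follows from the Hardy--Littlewood--Sobolev inequality if $|j-l|\le1$, and from H\"older's inequality otherwise. Such an operator is therefore bounded from $Y$ to $X$. By the dispersive estimate and the $TT^*$ argument,
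\begin{equation}\label{str}
\|e^{it\Delta}f\|_Z\lesssim\|f\|_2,\qquad\Big\|\int_0^1e^{-it'\Delta}F\,dt'\Big\|_2+\Big\|\int_0^te^{i(t-t')\Delta}F\,dt'\Big\|_Z\lesssim\|F\|_Y .
\end{equation}

Given a function $W(t,x)$, we consider the equation
\begin{equation}\label{eqh}
Ph+\cF(h)=0,\qquad\cF(h)=N(W+h)-N(W).
\end{equation}
If $\sup_j\|W\|_{L^q(J_j)}$, $\|h\|_X$ and $\|h'\|_X$ are at most $\delta$, then for every weight $\varpi(t,x)\ge0$,
\begin{equation}\label{lip}
\|\varpi(\cF(h)-\cF(h'))\|_Y\lesssim\delta^{p-1}\|\varpi(h-h')\|_X .
\end{equation}
Hence, for small $W$ and small $h(0)\in L^2$, equation \eqref{eqh} has a unique small solution in $Z$. It is continuous in $L^2$ and is a Lipschitz function of $h(0)$. No regularity of $W$ is assumed.

\begin{proposition}[Shielding of a half-space]\label{pr:shield}
There exist $\delta_0>0$ and $j_*$ with the following property. Assume that $\sup_j\|W\|_{L^q(J_j)}\le\delta_0$, and let $h$ solve \eqref{eqh} with $\|h(0)\|_2\le\delta_0$. Let $j_0\ge j_*$ and $\varrho=\|\one_{x_1>-1}h\|_{Z[0,4^{-j_0}]}$. Then \eqref{eqh} has a solution $h^\sharp$ such that
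\[
\|h^\sharp-h\|_Z\lesssim\varrho,\qquad\|\one_{x_1>0}h^\sharp\|_{Z[0,4^{-j}]}\lesssim\exp(-4^{\theta j})\quad\text{for all }j>j_0 .
\]
\end{proposition}

\subsection{A right inverse with a one-sided Gaussian weight}
Let $\varphi(t,x)=\mu e^{-2t}\max(x_1,0)^2$, where $0<\mu<\frac1{20}$ is a small constant fixed in the next lemma. Let $D_1=-i\p_{x_1}$, and let $m(\xi)=\pi^{-1/2}\int_{-\infty}^\xi e^{-a^2}da$, extended as an entire function.

\begin{lemma}\label{le:G}
For $\mu$ small, there is a linear operator $\cG$ such that $P\cG F=F$ and $\|e^\varphi\cG F\|_Z\lesssim\|e^\varphi F\|_Y$.
\end{lemma}

\begin{proof}
Let $\one_0$ be the indicator function of $\{x_1<1\}$ and, for $j\ge1$, let $\one_j$ be that of $\{j\le x_1<j+1\}$. Put $\eta_j(t)=2\mu e^{-2t}j$, which is the slope of $\varphi(t)$ at $x_1=j$. We define $\cG F=\sum_{j\ge0}\cG_j(\one_jF)$, where
\[
\cG_jF(t)=-i\int_0^1e^{i(t-t')\Delta}\Big[\one_{t>t'}-m\Big(D_1-\frac j2-i\eta_j(t')\Big)\Big]F(t')\,dt' .
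\]
The term containing $m$ is a free wave, so $P\cG_jF=F$. We claim that
\begin{equation}\label{block}
\|\one_le^\varphi\cG_j(\one_jF)\|_Z\lesssim e^{-c(l-j)^2}\|\one_je^\varphi F\|_Y .
\end{equation}
As $q'\le2\le q$, we have $\|f\|_Z^2\lesssim\sum_l\|\one_lf\|_Z^2$ and $\sum_j\|\one_jF\|_Y^2\le\|F\|_Y^2$. The lemma thus follows from \eqref{block} by Schur's test.

Fix $l,j$ and $t\ne t'$. Put $\tau=t-t'$, $\eta=\eta_l(t)\ge0$ and $\omega=\eta-\eta_j(t')$. The conjugation $A\mapsto e^{\eta x_1}Ae^{-\eta x_1}$ replaces $\xi_1$ by $\xi_1+i\eta$ in a Fourier multiplier. It turns the operator under the integral sign into $e^{i\tau\eta^2+\tau\eta j}e^{i\tau\Delta}\mathfrak m(D_1-\frac j2)$, where
\begin{align*}
\mathfrak m(\xi)&=e^{2\tau\eta\xi}\big[\one_{\tau>0}-m(\xi+i\omega)\big]\\
&=\frac{\operatorname{sgn}\tau}{\sqrt\pi}\int_\RR e^{-(a+i\omega)^2+2\tau\eta a}\,\Big[\one_{\tau(\xi-a)<0}\,e^{2\tau\eta(\xi-a)}\Big]\,da .
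\end{align*}
The same formula shows that the symbol is bounded for $0\le\im\xi_1\le\eta$, which justifies the conjugation. As a function of $\xi$, the last bracket is bounded by $1$ and has variation at most $2$. It is therefore a multiplier on $L^{q'}$ of bounded norm, and
\[
\|\mathfrak m(D_1-\tfrac j2)\|_{L^{q'}\to L^{q'}}\lesssim e^{\omega^2+\tau^2\eta^2}.
\]
By the choice of $\eta$ and the convexity of $\varphi$ in $x_1$,
\[
\one_le^{\varphi(t,x)-\eta x_1}\lesssim e^{\varphi(t,l)-\eta l},\qquad\one_je^{\eta x_1-\varphi(t',x)}\le e^{\eta j-\varphi(t',j)+|\omega|}.
\]
These bounds also hold on the unbounded cell, since $\eta=0$ if $l=0$, and $\omega=\eta\ge0$ if $j=0$. Altogether,
\begin{equation}\label{fact}
\one_le^{\varphi(t)}\cG_j(\one_jF)(t)=M(t)\int_0^1e^{i(t-t')\Delta}B(t,t')\big(\one_je^{\varphi}F\big)(t')\,dt',
\end{equation}
where $M(t)$ is the multiplication by a uniformly bounded function, $\|B(t,t')\|_{L^{q'}\to L^{q'}}\lesssim e^\Xi$, and
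\[
\Xi=\varphi(t,l)-\varphi(t',j)-\eta(l-j-\tau j)+2\omega^2+\tau^2\eta^2 .
\]

Let $\mu'=\mu e^{-2t'}$, $z=e^{-\tau}l$ and $D=(z-j)^2+\tau^2z^2$. The first three terms of $\Xi$ add up to
\[
-\mu'\Big[(z-j)^2+2zj\big(1-(1+\tau)e^{-\tau}\big)\Big]\le-\frac{\mu'}4D .
\]
Here we used $1-(1+\tau)e^{-\tau}\ge\tau^2/4$ for $|\tau|\le1$, and $z^2\le(z-j)^2+2zj$. Next, $\eta=2\mu'e^{-\tau}z$ and $\omega=2\mu'(e^{-\tau}z-j)$, so that $\omega^2+\tau^2\eta^2\lesssim\mu^2D$. Finally $(l-j)^2\lesssim D$. For $\mu$ small, we obtain $\Xi\le-c(l-j)^2$.

The $X$ part of \eqref{block} now follows from \eqref{fact} and the dispersive estimate. The $L^\infty L^2$ part follows from \eqref{fact} and the second bound in \eqref{str}, applied for each fixed $t$.
\end{proof}

\subsection{Iteration}
\begin{lemma}\label{le:step}
There is $\delta_1>0$ such that the following holds. Let $h$ solve \eqref{eqh}, with $\sup_j\|W\|_{L^q(J_j)}\le\delta_1$ and $\|h\|_Z\le\delta_1$. Then \eqref{eqh} has a solution $h'$ with
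\[
\|h'-h\|_Z+\|\one_{x_1>0}\,e^\varphi h'\|_Z\lesssim\varrho:=\|\one_{x_1>-2}h\|_Z .
\]
\end{lemma}

\begin{proof}
Let $\chi(x_1)\in[0,1]$ be smooth, equal to $0$ for $x_1\le-2$ and to $1$ for $x_1\ge-1$. Let $f_0=\cG_0([P,\chi]h)$. We first show that
\begin{equation}\label{f0}
\|e^\varphi f_0\|_Z\lesssim\varrho .
\end{equation}
We have $[P,\chi]h=P(\chi h)+\chi\cF(h)$, and by Duhamel's formula
\[
\cG_0P(\chi h)=\chi h-e^{it\Delta}\big[(1-m(D_1))(\chi h)(0)+m(D_1)e^{-i\Delta}(\chi h)(1)\big].
\]
Thus $\|f_0\|_Z\lesssim\varrho$ by \eqref{str} and \eqref{lip}. This settles the region $x_1\le0$, where $\varphi=0$.

In the variable $x_1$, the kernel of $\cG_0$ is a constant times
\[
K(\tau,x)=\int_\RR e^{ix\xi-i\tau\xi^2}\big(\one_{\tau>0}-m(\xi)\big)\,d\xi,\qquad K(-\tau,x)=-\overline{K(\tau,x)} .
\]
For $0<\tau\le1$ and $x\ge1$, we move the contour to $\xi=a+ib$, with $b=\frac x8+\frac12\max(-a,0)$. There,
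\[
|e^{ix\xi-i\tau\xi^2}|=e^{-xb+2\tau ab},\qquad|1-m(\xi)|\le\one_{a<0}+e^{b^2-a^2}.
\]
For $a\ge0$ we use $2ab\le\frac{a^2}2+2b^2$, and for $a<0$ we use $b^2-a^2\le\frac{x^2}{32}$. In both cases the integrand is $O(e^{-x^2/16-|a|/2})$. Hence $|K|+|\p_xK|\lesssim e^{-x^2/20}$ for $x\ge1$ and $0<|\tau|\le1$.

Now $[P,\chi]h=2\p_1(\chi'h)-\chi''h$ is supported in $-2\le x_1\le-1$. For $x_1>0$, it follows that
\[
|f_0(t,x)|\lesssim e^{-x_1^2/20}\int_0^1\!\!\int_{-2}^{-1}\big|e^{i(t-t')\p_2^2}h(t',x_1',x_2)\big|\,dx_1'\,dt',
\]
where $x_2$ and the propagator are absent if $d=1$. Minkowski's inequality then gives \eqref{f0}. When $d=2$, we also use the one dimensional Strichartz estimate in $L^\infty_tL^2_{x_2}\cap L^8_tL^4_{x_2}$, and H\"older's inequality on each $J_j$.

We look for $h'=(1-\chi)h+f$, where
\[
f=f_0-\cG\big[\cF((1-\chi)h+f)-(1-\chi)\cF(h)\big].
\]
Any such $h'$ solves \eqref{eqh}. For $f=0$, the bracket is supported in $-2\le x_1\le-1$, and its norm in $Y$ is $O(\varrho)$. By Lemma \ref{le:G}, \eqref{f0}, and \eqref{lip} with $\varpi=e^\varphi$, the right-hand side is a contraction of a ball $\|e^\varphi f\|_Z\le C\varrho$ if $\delta_1$ is small. Its fixed point gives the result.
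\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:shield}]
We construct solutions $h_j$, $j\ge j_0$, starting from $h_{j_0}=h$. Let
\[
\varrho_j=\|\one_{x_1>-1/j}\,h_j\|_{Z[0,4^{-j}]},\qquad\text{so that }\varrho_{j_0}\le\varrho .
\]
We rescale $[0,4^{-j}]$ to $[0,1]$, and translate the plane $x_1=-1/j$ to $x_1=-2$. This preserves the norms and the assumption on $W$. Lemma \ref{le:step} gives a solution $h_{j+1}$ on $[0,4^{-j}]$, which we extend to $[0,1]$ by solving \eqref{eqh}. By the Lipschitz dependence on the data, $\|h_{j+1}-h_j\|_Z\lesssim\varrho_j$.

In the rescaled variables, the region $x_1>-1/(j+1)$ becomes $x_1>\frac{2^j}{j(j+1)}-2$. Therefore, if $j_*$ is large,
\[
\varrho_{j+1}\le C\exp(-c\,4^jj^{-4})\,\varrho_j\le\exp(-4^{\theta(j+1)})\,\varrho_j .
\]
In particular $\|h_j\|_Z\lesssim\delta_0$ for all $j$, so the construction can be continued if $\delta_0\ll\delta_1$. The sequence converges in $Z$ to a solution $h^\sharp$, and $\|h^\sharp-h_j\|_Z\lesssim\varrho_j$ for all $j\ge j_0$. Both estimates follow.
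\end{proof}

\section{Destruction of the soliton by a small wave}\label{s:destroy}

\begin{proposition}\label{pr:destroy}
Let $\eta>0$. For every large enough $k$, there exist a solution $\Phi$ of \eqref{nls} on $(-\infty,-1]$, a global solution $U$, and $c>0$, with the following properties.
\begin{itemize}
\item[(i)] $\cC\Phi$ extends to a solution on $[0,1]$, with $\|\cC\Phi\|_Z\le\eta$ and
\[
\|\one_{x_1>-k-1}\,\cC\Phi\|_{Z[0,\sigma]}\lesssim\exp(-c\sigma^{-\theta})\qquad\text{for }0<\sigma\le1 .
\]
\item[(ii)] $\|U-R-\Phi\|_{S((-\infty,t])}\lesssim\exp(-c|t|^\theta)$ for $t\le-1$.
\item[(iii)] $U\in L^q([-1,\infty))$.
\end{itemize}
\end{proposition}

\begin{proof}
We first fix a small amplitude $\epsilon>0$, and then take $k$ large. Constants do not depend on $k$.

\smallskip
{\bf Step 1.} The incoming wave. Let $g$ and $\Psi$ be given by Lemma \ref{le:gev}, so that $\Psi(0)=\epsilon g$. Let $\Phi_0$ be the small global solution which equals $\cC\Psi$ for $t\le-1$. For $t\le-1$ and $|\alpha|\le2$, that lemma gives
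\begin{equation}\label{Phi0}
|\p_x^\alpha\Phi_0|\lesssim|t|^{-\frac d2},\qquad|\p_x^\alpha\Phi_0|\lesssim e^{-c|x|^\theta}\quad\text{if }|x|\ge3|t| .
\end{equation}
On $[-1,1]$, $\Phi_0$ is bounded in the Schwartz class. As $\epsilon\to0$, $\Phi_0/\epsilon$ converges in this class to the free wave which extends $\cC(e^{it\Delta}g)$. Computing this wave at $t=0$, we find
\begin{equation}\label{psi}
\psi:=\Phi_0(0)=\epsilon\,(4\pi i)^{-\frac d2}\,\hat g(\cdot/2)+o(\epsilon).
\end{equation}

Let $\nu=2/d$, and
\[
(n_1,n_2,n_3)=(4,1,3)\ \text{ if }d=1,\qquad(n_1,n_2,n_3)=\big((1,1),(1,-1),(2,0)\big)\ \text{ if }d=2 .
\]
For $l\in\mathbb Z^3$, a direct computation shows that
\begin{equation}\label{res}
\sum l_jn_j=0\ \text{ and }\ \sum l_j|n_j|^2=0\quad\Longleftrightarrow\quad l\in\mathbb Z\,(1,\nu,-\nu).
\end{equation}
Let $\vartheta_2=\vartheta_3=0$; the phase $\vartheta_1$ is chosen in Step 3. By Galilean invariance, the functions
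\[
\Phi_j(t,x)=e^{i\vartheta_j}e^{i(kn_j\cdot x-k^2|n_j|^2t)}\Phi_0(t,x-2kn_jt),\qquad j=1,2,3,
\]
are solutions, and $\cC\Phi_j(t,x)=e^{i\vartheta_j}\Psi(t,x+2kn_j)$ for $0<t\le1$. Set $\Phi_*=\Phi_1+\Phi_2+\Phi_3$.

We define $\cC\Phi$ as the solution on $[0,1]$ with the same value at $t=0$ as $\cC\Phi_*$. By Lemma \ref{le:gev}, the cross terms in $N(\cC\Phi_*)$ are $O(\exp(-ct^{-\theta}))$ in $L^{q'}_x$. So \eqref{str} and \eqref{lip} give
\begin{equation}\label{PhiPhi}
\|\cC\Phi\|_Z\lesssim\epsilon,\qquad\|\cC\Phi-\cC\Phi_*\|_{Z[0,\sigma]}\lesssim\exp(-c\sigma^{-\theta}).
\end{equation}
The first coordinate of each $n_j$ is at least $1$. Hence (i) follows from \eqref{PhiPhi} and Lemma \ref{le:gev}.

\smallskip
{\bf Step 2.} Construction of $U$ for $t\le-1$. We write $U=R+\Phi_*+\rho$. The equation of $\rho$ is
\begin{equation}\label{eqrho}
P\rho+N(R+\Phi_*+\rho)-N(R+\Phi_*)+\Sigma=0,\qquad\Sigma=N(R+\Phi_*)-N(R)-\sum_jN(\Phi_j).
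\end{equation}
Each monomial of $\Sigma$ involves at least two of the functions $R,\Phi_1,\Phi_2,\Phi_3$, whose centers are at least $2k|t|$ apart. By \eqref{Phi0}, there is $c_2>0$ such that
\[
\|\langle x\rangle\Sigma(t)\|_{H^2}\lesssim\omega(t)^2,\qquad\omega(t):=\exp(-c_2|kt|^\theta).
\]
We use the norm $\|f\|_{(k)}=\|f\|_2+k^{-2}\|f\|_{H^2}$, for which \eqref{lin} holds uniformly in $k$. By \eqref{Phi0}, the multiplication by $N'(R+\Phi_*)-N'(R)$ has operator norm $O(t^{-2})$ for $\|\cdot\|_{(k)}$. On the set where $\|\rho(t)\|_{(k)}\le\omega(t)$ for all $t\le-1$, the terms of higher order in $\rho$ have Lipschitz constant $O(k^C\omega(t))=O(t^{-2})$. Finally,
\[
\int_{-\infty}^t\langle t-t'\rangle^3|t'|^{-2}\omega(t')\,dt'\lesssim k^{-\frac\theta2}\omega(t).
\]
Indeed, let $a=t-t'$ and $\varsigma=a|t'|^{\theta-1}$. Then $\omega(t')\le\omega(t)e^{-ck^\theta\varsigma}$ and $\langle a\rangle^5\le\langle\varsigma\rangle^5|t'|$, so the integrand is $O(k^{-\theta/2}a^{-1/2}\langle a\rangle^{-2}\omega(t))$.

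For large $k$, the Duhamel formula for $\mathcal U$ starting from $t=-\infty$ therefore defines a contraction of this set. We obtain a solution of \eqref{eqrho} with $\|\rho(t)\|_{H^2}\le k^2\omega(t)$. Together with \eqref{PhiPhi}, this proves (ii).

For the weights $\varpi=\min(\langle x\rangle,A)$, equation \eqref{eqrho} gives
\[
\frac d{dt}\|\varpi\rho\|_2\lesssim\|\rho\|_{H^1}+t^{-2}\|\varpi\rho\|_2+\|\langle x\rangle\Sigma\|_2 .
\]
Integrating from $-\infty$ and letting $A\to\infty$, we get $\|x\rho(-1)\|_2\lesssim1$. The operator $x+2it\nabla$ commutes with Galilean boosts. Hence, uniformly in $k$,
\begin{equation}\label{JU}
\|(x-2i\nabla)U(-1)\|_2\lesssim1 .
\end{equation}

\smallskip
{\bf Step 3.} The collision. For $|t|\le1$, we have $\|\Sigma(t)\|_2+\|Q\Phi_*(t)\|_2\lesssim\langle kt\rangle^{-2}$. By the perturbation lemma, $U$ exists on $[-1,1]$ and
\begin{equation}\label{rho}
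\|\rho\|_{S([-1,1])}\lesssim k^{-1}.
\end{equation}
Since $L_-Q=0$, the linearized flow preserves the scalar product with $R$. Thus \eqref{eqrho} gives
\[
\frac d{dt}(\rho,R)=-\im\int\Sigma\bar R+O\Big(\int Q\big(|\rho||\Phi_*|+|\rho|^2+|\rho|^q\big)\Big),
\]
and so
\begin{equation}\label{flux}
(\rho(1),R(1))=-\im\int_{-1}^1\!\int\Sigma\bar R\,dx\,dt+O(k^{-2}).
\end{equation}

Each monomial of $\Sigma\bar R$ is a product of $\nu+1$ factors among $R,\Phi_1,\Phi_2,\Phi_3$, and of $\nu+1$ conjugate factors. It contains $\bar R$, and at least one $\Phi_j$ or $\bar\Phi_j$. Let $l_j$ be the number of factors $\Phi_j$ minus the number of factors $\bar\Phi_j$. In the variable $t'=kt$, the monomial is the product of
\[
\exp\Big(ik\sum l_j(n_j\cdot x-|n_j|^2t')\Big)
\]
and of an amplitude, restricted to $|t'|\le k$. This amplitude converges in $L^1(\RR^{1+d})$ as $k\to\infty$, because it is dominated by $CQ(x)\langle x-2n_jt'\rangle^{-2}$.

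By the Riemann--Lebesgue lemma and \eqref{res}, the monomial contributes $o(1/k)$ to \eqref{flux}, unless $l$ is a multiple of $(1,\nu,-\nu)$. If $l=0$, the monomial is real. In view of the number of factors, the only other possibility is $\Phi_1\Phi_2^\nu\bar\Phi_3^\nu\bar R$, which appears $\nu+1$ times. Therefore
\begin{gather*}
\lim_{k\to\infty}k\,(\rho(1),R(1))=-(\nu+1)\im(e^{i\vartheta_1}\mathcal I),\\
\mathcal I=\iint Q(x)\,\psi(x-2n_1t)\,\psi^\nu(x-2n_2t)\,\bar\psi^\nu(x-2n_3t)\,dx\,dt .
\end{gather*}
As $\hat g\ge0$ and $\hat g(0)>0$, \eqref{psi} shows that $\mathcal I\ne0$ for small $\epsilon$. We choose $\vartheta_1$ so that the limit equals $-2\kappa$, with $\kappa>0$. By \eqref{rho}, for large $k$,
\begin{equation}\label{loss}
\|R(1)+\rho(1)\|_2^2\le\|Q\|_2^2-3\kappa/k .
\end{equation}

\smallskip
{\bf Step 4.} Scattering. Let $V$ be the solution with $V(-1)=e^{-i|x|^2/4}U(1)$. It suffices to show that $V$ remains bounded in $H^1$ up to time $0$, for then $U=\cC V$ on $[1,\infty)$ and (iii) holds. The quantity $\|(x+2it\nabla)U\|_2^2-\frac{8t^2}q\|U\|_q^q$ is conserved \cite{Caz}, and it equals $8E(V)$ at $t=1$. So $E(V)\le C$ by \eqref{JU}.

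Take smooth cutoffs $\chi_1,\chi_2,\chi_3$ with values in $[0,1]$ and gradients $O(1/k)$, as follows. We require $\chi_1^2+\chi_2^2=1$, with $\chi_1=1$ for $|x|\le k/2$ and $\chi_1=0$ for $|x|\ge k$. The function $\chi_3$ equals $1$ for $k/2\le|x|\le k$, and is supported in $k/4\le|x|\le3k/2$. The waves $\Phi_j(1)$ are centered at distance at least $2k$ from the origin. By \eqref{rho} and \eqref{loss}, at time $-1$,
\begin{equation}\label{init}
\|\chi_1V\|_2^2\le\|Q\|_2^2-2\kappa/k,\qquad\|\chi_2V\|_2\lesssim\epsilon,\qquad\|\chi_3V\|_2\lesssim1/k .
\end{equation}
Let $\delta_2$ be a small absolute constant, with $\epsilon\ll\delta_2$. Consider an interval $[-1,t^*]\subset[-1,0]$ on which
\begin{equation}\label{boot}
\|\chi_1V\|_2^2\le\|Q\|_2^2-\kappa/k,\qquad\|V\|_{L^2(|x|\ge k/2)}\le\delta_2 .
\end{equation}

Let $f\in H^1$ with $|f|=|V(t)|$. We apply the inequality $\|\phi\|_{d/(d-1)}\lesssim\|\nabla\phi\|_1$ to $\phi=\chi_2|f|^2$. This gives
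\[
\int\chi_2^2|f|^q\lesssim\delta_2^{\frac4d}\big(\|\nabla(\chi_2f)\|_2^2+k^{-2}\big).
\]
Moreover $1-\chi_1^q\lesssim\chi_2^2$, and $\|\nabla(\chi_1f)\|_2^2+\|\nabla(\chi_2f)\|_2^2=\|\nabla f\|_2^2+O(k^{-2})$. Using \eqref{gn} for $\chi_1f$, we obtain
\begin{equation}\label{coer}
E(f)\ge E(\chi_1f)+\tfrac14\|\nabla(\chi_2f)\|_2^2-Ck^{-2}\ge\frac{c\kappa}k\|\nabla f\|_2^2-1 .
\end{equation}
Now take $f=e^{ia\chi_j^2}V$ with $a\in\RR$. Then $E(f)+1$ is a nonnegative quadratic polynomial in $a$, and its discriminant is nonpositive. Since $E(V)\le C$, this yields
\[
\Big|\frac d{dt}\|\chi_jV\|_2^2\Big|=2\Big|\int\nabla(\chi_j^2)\cdot\im(\bar V\nabla V)\Big|\lesssim\|V\nabla(\chi_j^2)\|_2\lesssim\frac1k\|\chi_3V\|_2,\qquad j=1,2,3 .
\]
The case $j=3$ and \eqref{init} give $\|\chi_3V\|_2\lesssim1/k$. Then $\|\chi_1V\|_2^2$ and $\|\chi_2V\|_2^2$ vary by $O(k^{-2})$. For large $k$, both inequalities in \eqref{boot} are thus strict. By continuity, they hold as long as $V$ exists in $[-1,0]$. Finally, \eqref{coer} with $f=V$ gives the $H^1$ bound.
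\end{proof}

\section{Proof of the theorems}\label{s:end}

\begin{proof}[Proof of Theorem \ref{th:remove}]
Let $t_0$, $t_n$ and $u_n$ be as in Section \ref{ss:ren}. The time $t_0$ does not depend on $\eta$, and the flow from $t_0$ back to $0$ is defined and continuous near $u(t_0)$. So it suffices to perturb $u$ by at most $2\eta$ at time $t_0$, for an arbitrary $\eta\le\delta_0$. We fix $k\ge k_0$, $\Phi$ and $U$ by Proposition \ref{pr:destroy}, and set $r=U-R-\Phi$. Constants may now depend on all these choices, but not on $n$ or $j$.

\smallskip
{\bf Step 1.} The perturbation. Let $W_n=(u_n-R)\one_{x_1<-k|t|}$ on $[-T_n,-1]$, and $W_n=0$ for $t<-T_n$. The transform $\cC$ sends the interval $[-2^{j+1},-2^j]$ to $J_j$, and the region $\{x_1>-k|t|\}$ to $\{x_1>-k\}$. By \eqref{Wsmall} and \eqref{conv}, the norms $\|\cC W_n\|_{L^q(J_j)}$ are at most $\delta_0$, and they tend to $0$ for each $j$.

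Let $h_n^0$ solve \eqref{eqh} with $W=\cC W_n$ and $h_n^0(0)=\cC\Phi(0)$. By \eqref{str}, \eqref{lip} and dominated convergence,
\[
\|h_n^0-\cC\Phi\|_Z^2\lesssim\sum_j\|\cC W_n\|_{L^q(J_j)}^2\|\cC\Phi\|_{L^q(J_j)}^2\to0 .
\]
Choose $j_n\to\infty$ so slowly that $\|h_n^0-\cC\Phi\|_Z\le\exp(-4^{\theta j_n})$. By Proposition \ref{pr:destroy}(i),
\[
\|\one_{x_1>-k-1}h_n^0\|_{Z[0,4^{-j}]}\lesssim\exp(-c4^{\theta j})\qquad\text{for }j\le j_n .
\]
We apply Proposition \ref{pr:shield}, translated by $-k$ in $x_1$, with $j_0=j_n$. It gives a solution $h_n^\sharp$ with $\|h_n^\sharp-h_n^0\|_Z\lesssim\exp(-c4^{\theta j_n})$. Treating the cases $j\le j_n$ and $j>j_n$ separately, we see that $\|\one_{x_1>-k}h_n^\sharp\|_{Z[0,4^{-j}]}\lesssim\exp(-c4^{\theta j})$ for all $j$. Hence $h_n=\cC h_n^\sharp$ satisfies $Ph_n+N(W_n+h_n)-N(W_n)=0$ for $t\le-1$, and
\begin{equation}\label{hn}
\|h_n-\Phi\|_{S((-\infty,-1])}\to0,\qquad\|\one_{x_1>-k|t|}h_n\|_{L^q(I_j)}\lesssim\exp(-c2^{\theta j}).
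\end{equation}

\smallskip
{\bf Step 2.} Control up to the collision. Let $z_n=u_n+h_n+r$. Then $Pz_n+N(z_n)=G_n$, where
\[
G_n=N(z_n)-N(u_n)-\big[N(W_n+h_n)-N(W_n)\big]-\big[N(U)-N(R)-N(\Phi)\big].
\]
By \eqref{conv} and \eqref{hn}, $\|G_n\|_{L^{q'}(I_j)}\to0$ for each $j$.

We also need a bound which is uniform in $n$. Let $\Theta=|u_n|+|R|+|h_n|+|\Phi|+|r|$, so that $\|\Theta\|_{L^q(I_j)}^q\lesssim2^j$. Where $x_1>-k|t|$, we have $W_n=0$, and therefore
\[
|G_n|\lesssim\Theta^{p-1}(|h_n|+|\Phi|+|r|).
\]
Where $x_1<-k|t|$, we have $u_n=W_n+R$. We compare $z_n$ with $W_n+h_n$, $u_n$ with $W_n$, and $U$ with $\Phi$, and find
\[
|G_n|\lesssim\Theta^{p-1}(|R|+|r|).
\]
By \eqref{hn}, Proposition \ref{pr:destroy}(i)--(ii) and the decay of $Q$, we conclude that $\|G_n\|_{L^{q'}(I_j)}\lesssim\exp(-c2^{\theta j})$.

Let $v_n$ be the solution with $v_n(-T_n)=z_n(-T_n)$. As long as $\|v_n-z_n\|_{L^q([-T_n,t])}\le1$ and $t\le-1$, Proposition \ref{pr:stab} applies on each $I_j\cap[-T_n,t]$ with a fixed $A$. Combining these estimates,
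\[
\|v_n-z_n\|_{S([-T_n,t])}\lesssim\sum_j\exp(C2^{0.99j})\|G_n\|_{L^{q'}(I_j)} .
\]
Since $\theta>0.99$, the right-hand side tends to $0$ by dominated convergence. By continuity, $v_n$ exists on $[-T_n,-1]$ for large $n$, and
\begin{equation}\label{vn}
\|v_n(-T_n)-u_n(-T_n)\|_2\le\eta+o(1),\qquad v_n(-1)=U(-1)+(u_n-R)(-1)+o_{L^2}(1).
\end{equation}

\smallskip
{\bf Step 3.} Continuation. Let
\[
w_n(t,x)=e^{-i(\gamma(t_n)+1)}\la_n^{\frac d2}\,w\big(\la_n^2(t+1),\,x(t_n)+\la_nx\big),\qquad t\in I_n^*=[-1,-1+\la_n^{-2}T^*).
\]
By \eqref{bubble} and \eqref{vn}, $v_n(-1)-U(-1)-w_n(-1)\to0$ in $L^2$. The functions $U$ and $w_n$ are bounded in $S(I_n^*)$, by Proposition \ref{pr:destroy}(iii) and the assumption on $w$. Moreover,
\[
\|N(U+w_n)-N(U)-N(w_n)\|_{L^{q'}(I_n^*)}\to0 .
\]
Indeed, by density in $L^q$ we may assume that $U$ and $w$ are bounded with compact support, and then this follows from $\la_n\to0$. By the perturbation lemma, $v_n$ exists on $I_n^*$ and $\|v_n-U-w_n\|_{S(I_n^*)}\to0$.

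We finally undo the scaling \eqref{un}. For large $n$, we obtain solutions in $L^q([t_0,t_n+T^*))$ which are $2\eta$-close to $u$ at time $t_0$. At time $T+t$, the contribution of $w_n$ is $w(T+t-t_n)$, which tends to $w(t)$. Since $U$ scatters, its contribution is $o(1)$ plus the free evolution of a fixed profile concentrated at scale $\la_n$. This tends weakly to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Take $\alpha^*$ as in Theorem \ref{th:MR}, and so small that all data of mass less than $\alpha^*$ scatter. The sets $\cS_\pm$ are open, and complex conjugation exchanges them. It is thus enough to show that every Schwartz function $u_0\in\mathcal B\setminus\cS_+$ lies in the closure of $\cS_+$.

For $\tau>0$, the solution with data $e^{-i\tau|x|^2/4}u_0$ is
\[
(1-\tau t)^{-\frac d2}\,e^{-\frac{i\tau|x|^2}{4(1-\tau t)}}\,u\Big(\frac t{1-\tau t},\frac x{1-\tau t}\Big).
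\]
It has the same $L^q$ norm as $u$, which is infinite, on a subinterval of $[0,1/\tau)$. So it is an $H^1$ solution which blows up in finite time. By Theorem \ref{th:MR}, it is a one bubble solution. Its profile satisfies $\|u^*\|_2^2=\|u_0\|_2^2-\|Q\|_2^2<\alpha^*$, and so $u^*\in\cS_+$. By Theorem \ref{th:remove}, $e^{-i\tau|x|^2/4}u_0$ lies in the closure of $\cS_+$. We conclude by letting $\tau\to0$.
\end{proof}

\appendix
\section{Small solutions with Gevrey data}

\begin{lemma}\label{le:gev}
There is $g\in C_c^\infty(\{|x|<1\})$, with $\hat g\ge0$ and $\hat g(0)>0$, such that the following holds for small $\epsilon>0$. The solution $\Psi$ of \eqref{nls} with $\Psi(0)=\epsilon g$ is bounded in every $H^m$ on $[0,1]$, and for each $\alpha$,
\[
|\p_x^\alpha\Psi(t,x)|\lesssim\exp\big(-c(|x|/t)^\theta\big)\qquad\text{for }|x|\ge3,\ 0<t\le1 .
\]
\end{lemma}

\begin{proof}
Since $\theta<1$, there are cutoff functions whose Fourier transform is $O(e^{-2|\xi|^\theta})$: any cutoff in a Gevrey class of order between $1$ and $1/\theta$ will do. Let $g_0\ge0$ be such a function, even, nonzero and supported in $|x|<\frac12$, and let $g=g_0*g_0$. The norm $\|e^{|\xi|^\theta}\hat f\|_{L^1\cap L^2}$ defines an algebra, and it is preserved by conjugation and by $e^{it\Delta}$. For small $\epsilon$, $\Psi$ is therefore $O(\epsilon)$ in this norm on $[0,1]$.

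Let $\chi$ be a real even Gevrey cutoff as above, equal to $1$ on the unit ball. The inverse Fourier transform $\Gamma$ of $-|\xi|^2\chi(\xi)$ is $O(e^{-2|x|^\theta})$. For $M\ge1$, set $\Gamma_M=M^{d+2}\Gamma(M\cdot)$. The convolution with $\Gamma_M$ is self-adjoint, and
\[
i\Psi_t+\Gamma_M*\Psi+|\Psi|^{p-1}\Psi=O_{L^2}\big(M^2e^{-M^\theta}\big).
\]
For $D\ge1$, let $\phi(x)=M^\theta\min\big(1,(|x|-1)_+/D\big)$. Then $|\phi(x)-\phi(x')|$ is bounded both by $M^\theta|x-x'|/D$ and by $|M(x-x')|^\theta$. It follows that
\[
\|e^\phi\,\Gamma_M*(e^{-\phi}f)-\Gamma_M*f\|_2\le\|f\|_2\int|\Gamma_M(x)|\,e^{|Mx|^\theta}\,\frac{M^\theta|x|}D\,dx\le\frac{C_1M^{1+\theta}}D\|f\|_2 .
\]
Hence
\[
\frac d{dt}\|e^\phi\Psi\|_2\le\frac{C_1M^{1+\theta}}D\|e^\phi\Psi\|_2+CM^2,
\]
and $\phi=0$ on the support of $g$. Given $t$, we take $M=D/(2C_1t)$. Gronwall's lemma gives $\|e^\phi\Psi(t)\|_2\lesssim M^2e^{M^\theta/2}$, and so
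\[
\|\Psi(t)\|_{L^2(|x|\ge1+D)}\lesssim\exp\big(-c(D/t)^\theta\big).
\]
This bound is trivial when $M<1$. The pointwise estimates follow by interpolation with the $H^m$ bounds on unit balls.
\end{proof}

\end{document}
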